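\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Bergman and Szeg\H{o} Estimates on Products]{Weighted Bergman and Szeg\H{o} Estimates on Products of Balls and on the Polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether the sharp Bekoll\'e--Bonami estimate on the ball extends to products of balls. For two factors it does, up to a logarithm that cannot be dropped. On the polydisc of dimension six it fails by a power. For $d\geq2$ factors the $L^2$ exponent is at most $\frac32-\frac1d$, whereas iteration gives $d$. The Szeg\H{o} projection of the polydisc and the multiple Hilbert transform obey an $A_2$ bound with exponent $\frac32$, up to logarithms, in any number of variables.
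\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega=\B_{n_1}\times\dots\times\B_{n_d}$ be a product of unit balls. Fix $b_c>-1$ for $1\le c\le d$, put $\gamma_c=n_c+1+b_c$, and let $dv$ be the probability measure on $\Omega$ with density proportional to $\prod_c(1-|z_c|^2)^{b_c}$. The Bergman projection and the Berezin transform are
\[
Pf(z)=\int_\Omega \frac{f(\zeta)\,dv(\zeta)}{\prod_c(1-z_c\overline{\zeta_c})^{\gamma_c}},
\qquad
\mathcal Bf(z)=\int_\Omega \prod_c\frac{(1-|z_c|^2)^{\gamma_c}}{|1-z_c\overline{\zeta_c}|^{2\gamma_c}}\,f(\zeta)\,dv(\zeta).
\]
We write $P^+$ for the operator whose kernel is the modulus of the kernel of $P$. On the polydisc $\D^d$ we take all $b_c=0$. The purpose of this paper is to find how fast the norms of these operators on $L^p(w)=L^p(w\,dv)$ can grow with the weight $w$.

A Carleson tent in a ball is either the ball itself or a set $\{\zeta:|1-\zeta\overline\xi|<r\}$ with $|\xi|=1$ and $0<r<1$. A tent in $\Omega$ is a product of Carleson tents, whose sizes need not be related. The Bekoll\'e--Bonami characteristic is
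\[
[w]_{B_p}=\sup_{T\text{ a tent}}\avg{w}_T\,\avg{w^{-1/(p-1)}}_T^{\,p-1},
\]
where $\avg{\cdot}_T$ is the average over $T$. If $A$ is the characteristic under discussion, then $X\lessapprox Y$ means $X\le CY\log^C(eA)$ with $C$ independent of the weight.

For one factor the sharp exponent is $\max\{1,\frac1{p-1}\}$. Using this in each variable multiplies the exponent by $d$. Our main theorem replaces $d$ by a number below $\frac32$.

\begin{theorem}\label{T:main}
If $d\ge2$ and $1<p<\infty$, then
\[
\norm{P}_{L^p(w)}\le\norm{P^+}_{L^p(w)}\lessapprox[w]_{B_p}^{\left(\frac32-\frac1d\right)\max\left\{1,\frac1{p-1}\right\}}.
\]
\end{theorem}

For two factors this is the exponent of a single ball, and it is sharp.

\begin{theorem}\label{T:two}
If $d=2$ and $1<p<\infty$, then $\norm{P}_{L^p(w)}\lessapprox[w]_{B_p}^{\max\{1,1/(p-1)\}}$, and the exponent cannot be lowered. On $\D^2$ there are, for all large $A$, weights with $[w]_{B_2}\lesssim A$ and $\norm P_{L^2(w)}\gtrsim A\sqrt{\log A}$.
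\end{theorem}

The natural guess is that the same exponent works for any number of factors. It does not.

\begin{theorem}\label{T:six}
If $d\ge6$ and $\kappa<\frac{25}{24}$, then no estimate $\norm P_{L^2(w)}\le C[w]_{B_2}^\kappa$ holds on $\D^d$.
\end{theorem}

For the Berezin transform the number of factors affects only the logarithm in our bound.

\begin{theorem}\label{T:berezin}
For every $d$ and $1<p<\infty$ we have $\norm{\mathcal B}_{L^p(w)}\lessapprox[w]_{B_p}^{1/(p-1)}$.
\end{theorem}

Our last theorem concerns the distinguished boundary. For a weight on $\R^d$ or $\mathbb T^d$, let $[w]_{A_2}=\sup_R\avg w_R\avg{w^{-1}}_R$, the supremum being over all axis-parallel rectangles. Let $h_R$ be the product Haar functions of a product dyadic grid.

\begin{theorem}\label{T:szego}
For every $d$,
\begin{equation}\label{E:bessel}
\sum_R\frac{|\langle f,h_R\rangle|^2}{\avg{w^{-1}}_R}\lessapprox[w]_{A_2}\int_{\R^d}|f|^2w.
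\end{equation}
Consequently the $d$-parameter dyadic square function has norm $\lessapprox[w]_{A_2}$ on $L^2(w)$. The $d$-fold Hilbert transform on $\R^d$ and the Szeg\H{o} projection of the polydisc have norm $\lessapprox[w]_{A_2}^{3/2}$ on $L^2(w)$.
\end{theorem}

Bekoll\'e and Bonami \cite{BB,Bek} characterized the weights for which $P$ is bounded on the disc and on the ball. The sharp exponent is due to Pott and Reguera \cite{PR} in one variable and to Rahm, Tchoundja and Wick \cite{RTW} on the ball. The latter paper, which is our starting point, asks for such results on other domains. They were obtained for several classes of domains with one-parameter geometry in \cite{HWW}. Product situations appear in \cite{Seh,HW}, but we know of no published improvement of the iterated exponent on the polydisc. The same is true of the iterated exponent $d$ for the multiple Hilbert transform; see \cite{Pet2,Hyt} for the one-parameter $A_2$ theorem and \cite{BP} for bi-parameter operators. The closest recent work concerns the strong maximal function. Lerner \cite{Ler} showed that its linear $A_2$ bound fails by a factor $\sqrt{\log}$, and our example on $\D^2$ is modelled on his. Ombrosi and Rey \cite{OR} improved its iterated exponent in every dimension.

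The argument of \cite{RTW} relies on the maximal function of an arbitrary weight, which is not bounded in several parameters. We count instead how often each point is used by a dyadic operator, and we improve the count by factoring the operator through points that lie below the source in some variables and above it in the others. The counterexample is built from two nested digital nets of the kind introduced by Faure \cite{Fau}. Theorem~\ref{T:szego} combines a counting lemma for Carleson families with a discrete Caccioppoli inequality.

Section~\ref{S:back} sets up the dyadic model, and Section~\ref{S:dyadic} estimates dyadic kernels and proves Theorem~\ref{T:berezin}. Theorem~\ref{T:main} is proved in Section~\ref{S:proof}. Section~\ref{S:ex} contains the examples for Theorems~\ref{T:two} and~\ref{T:six}. Section~\ref{S:szego}, which can be read on its own, proves Theorem~\ref{T:szego}. Section~\ref{S:concl} lists what remains open.

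\section{Background Information and Notation}\label{S:back}

We use the Bergman trees of \cite{ARS} in the form given in \cite[Sections 2 and 3]{RTW}. Each ball carries finitely many rooted trees. In each tree the vertices $\alpha$ index a partition of the ball into kubes $K_\alpha$. Let $|\alpha|$ be the generation of $\alpha$. Let $Q_\alpha$ denote both the set of descendants of $\alpha$, including $\alpha$, and the union of their kubes. There is $\rho>1$ such that, with $m(\alpha)=\rho^{-|\alpha|}$, the following hold.
\begin{itemize}
\item[(i)] $v(K_\alpha)\simeq v(Q_\alpha)\simeq m(\alpha)$, and $(1-|z|^2)^\gamma\simeq m(\alpha)$ on $K_\alpha$.
\item[(ii)] Each $Q_\alpha$ lies in a Carleson tent of comparable volume. Each Carleson tent lies in a set $Q_\alpha$ of comparable volume from one of the trees.
\item[(iii)] Any two points $z,\zeta$ lie in a set $Q_\alpha$ from one of the trees with $m(\alpha)\lesssim|1-z\overline\zeta|^\gamma$.
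\end{itemize}
In particular,
\begin{equation}\label{E:sparse}
\sum_{\beta\in Q_\alpha}m(\beta)\lesssim m(\alpha).
\end{equation}

Fix one tree for each factor and let $\cT$ be their product. For $R\in\cT$ define $K_R$, $Q_R$ and $m(R)$ as products. For $x\in Q_R$ let
\[
n_c(x,R)=|x_c|-|R_c|+1,
\]
the number of vertices on the path from $R_c$ to $x_c$. For $B\subset\{1,\dots,d\}$, the point $(x_B,y_{B^c})$ agrees with $x$ on $B$ and with $y$ elsewhere.

Let $1<r<\infty$, $A=[w]_{B_r}$, $L=\log(eA)$ and $\sigma=w^{-1/(r-1)}$. Write $w(x)$ and $\sigma(x)$ for the integrals over $K_x$. H\"older's inequality and (ii) give
\begin{equation}\label{E:weights}
m(x)^r\lesssim\sigma(x)^{r-1}w(x),\qquad \sigma(Q_R)^{r-1}w(Q_R)\lesssim A\,m(R)^r.
\end{equation}
For finitely supported $\mu,\nu\ge0$ on $\cT$ put
\[
\norm\mu=\Big(\sum\mu^r\sigma^{1-r}\Big)^{1/r},\qquad\norm\nu'=\Big(\sum\nu^{r'}w^{1-r'}\Big)^{1/r'}.
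\]
For a kernel $k\ge0$, let $\norm k$ be the best constant in $\sum_{x,y}k(x,y)\mu(x)\nu(y)\le\norm k\norm\mu\norm\nu'$. We compose kernels by $(k\circ k')(x,y)=\sum_zk(x,z)m(z)k'(z,y)$. The first inequality in \eqref{E:weights} gives
\begin{equation}\label{E:compose}
\norm{k\circ k'}\lesssim\norm k\norm{k'}.
\end{equation}
If $\mu(x)=\int_{K_x}|f|\,dv$ and $\nu(y)=\int_{K_y}|g|\,dv$, then $\norm\mu\le\norm f_{L^r(w)}$ and $\norm\nu'\le\norm g_{L^{r'}(\sigma)}$. By (iii), it therefore suffices to estimate, for each choice of trees, the kernel
\[
T(x,y)=\sum_{R:\ x,y\in Q_R}\frac1{m(R)}.
\]

We also use the dyadic form of Sawyer's testing theorem \cite{NTV,LSU,Tre}; see \cite{APR} for its use with tents. Let $\sigma,w$ be measures on a single tree and let $\tau_J\ge0$. Suppose that for every $J_0$,
\begin{equation}\label{E:testing}
\int\Big(\sum_{J\in Q_{J_0}}\tau_J\,\sigma(Q_J)\one_{Q_J}\Big)^2dw\le C_0\,\sigma(Q_{J_0}),
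\end{equation}
and that the same holds with $\sigma$ and $w$ interchanged. Then $\sum_J\tau_J\mu(Q_J)\nu(Q_J)\lesssim C_0^{1/2}\norm\mu\norm\nu'$, with $r=2$ in the norms.

\section{Estimates for Dyadic Kernels}\label{S:dyadic}

\begin{lemma}\label{L:count}
Let $X_R,Y_R\subset Q_R$ and $k(x,y)=\sum_R\one_{X_R}(x)\one_{Y_R}(y)/m(R)$.
\begin{itemize}
\item[(a)] If every point lies in at most $K$ of the sets $X_R$ and at most $K'$ of the sets $Y_R$, then $\norm k\lesssim(AK)^{1/r}(K')^{1/r'}$.
\item[(b)] Let $r=2$, and write $R'$ for $R$ with its second coordinate omitted. Suppose that
\[
X_R\subset\{x\in X_{R'}:n_2(x,R)\le H\},\qquad Y_R\subset\{y\in Y_{R'}:n_2(y,R)\le H\},
\]
where every point lies in at most $K$ of the sets $X_{R'}$ and at most $K'$ of the sets $Y_{R'}$. Then $\norm k^2\lesssim AHKK'$.
\end{itemize}
\end{lemma}

\begin{proof}
By H\"older's inequality and \eqref{E:weights},
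\[
\frac{\mu(X_R)\nu(Y_R)}{m(R)}\lesssim A^{1/r}\Big(\sum_{X_R}\mu^r\sigma^{1-r}\Big)^{1/r}\Big(\sum_{Y_R}\nu^{r'}w^{1-r'}\Big)^{1/r'}.
\]
Summing in $R$ proves (a).

For (b), fix $R'$. Restrict $\mu\one_{X_{R'}}$, $\nu\one_{Y_{R'}}$, $\sigma$ and $w$ to the points whose other coordinates lie in $Q_{R'}$, and push them forward to the second tree. By Cauchy--Schwarz this does not increase the norms. The new weights satisfy $\sigma(Q_J)w(Q_J)\lesssim A'm(J)^2$ with $A'=A\,m(R')^2$.

Let $\tau_J=1/m(J)$ on $H$ consecutive generations, and let $\tau_J=0$ elsewhere. By \eqref{E:sparse}, the left side of \eqref{E:testing} is at most
\[
2\sum_{J\in Q_{J_0}}\tau_J\sigma(Q_J)\sum_{J'\in Q_J}\frac{\sigma(Q_{J'})w(Q_{J'})}{m(J')}\lesssim A'H\sigma(Q_{J_0}).
\]
The dual condition is symmetric. These $H$ generations of vertices $J$ involve only $2H$ generations of points $x_2,y_2$, so successive groups of generations can be summed by Cauchy--Schwarz. Thus $R'$ contributes $\lesssim(AH)^{1/2}\norm{\mu\one_{X_{R'}}}\norm{\nu\one_{Y_{R'}}}'$. Now sum in $R'$.
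\end{proof}

Let $N=(N_c)$ and $M=(M_c)$ be vectors of powers of two. A \emph{triple of class $(N,M)$} is a triple $(x,R,y)$ with $x,y\in Q_R$ and
\[
N_c\le n_c(x,R)<2N_c,\qquad M_c\le n_c(y,R)<2M_c\qquad\text{for all }c.
\]
Let $T_{N,M}$ be the corresponding part of $T$, and put $V=\prod_c\max\{N_c,M_c\}$. The next lemma says that only the classes with $V\lessapprox A$ matter.

\begin{lemma}\label{L:trunc}
Let $r=2$. For a large enough $C_1$, the sum of $\norm{T_{N,M}}$ over the classes with $V\ge C_1AL^{2d}$ is $O(1)$. Moreover $\norm T\lesssim A^2$.
\end{lemma}

\begin{proof}
Let $B=\{c:N_c\ge M_c\}$ and $j\ge1$. Given a triple of the class, choose $z^1,\dots,z^j\in\cT$ as follows. For $c\in B$, the vertices $z^1_c,\dots,z^j_c$ move weakly upward along the path from $x_c$ to $R_c$. For $c\notin B$, they move weakly downward along the path from $R_c$ to $y_c$. There are at least $(V/j^d)^j$ choices. Put
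\[
R^0=(z^1_B,R_{B^c}),\qquad R^i=(z^{i+1}_B,z^i_{B^c})\quad(0<i<j),\qquad R^j=(R_B,z^j_{B^c}).
\]
The $R^i$ determine $R$, and
\begin{equation}\label{E:telescope}
\frac1{m(R)}=\frac{m(z^1)\cdots m(z^j)}{m(R^0)\cdots m(R^j)}.
\end{equation}
Hence $T_{N,M}\le(j^d/V)^j\,k^0\circ\dots\circ k^j$, where $k^i$ is a kernel as in Lemma~\ref{L:count} that sums over the possible $R^i$.

For $0<i<j$, the point $z^i$ leaves $\lesssim\prod_BN_c$ choices for $R^i$, and $z^{i+1}$ leaves $\lesssim\prod_{B^c}M_c$ choices. So $KK'\lesssim V$ for these kernels. For $i=0$ and $i=j$ we have $K,K'\lesssim V$. Lemma~\ref{L:count}(a) and \eqref{E:compose} give
\[
\norm{T_{N,M}}\lesssim\big(Cj^d(A/V)^{1/2}\big)^jA^{1/2}V^{3/2}.
\]
Take $j$ to be the integer part of a small multiple of $(V/A)^{1/(2d)}$, so that the bracket is at most $\frac12$. There are $O(\log^{2d}(eV))$ classes with a given $V$, and the first claim follows. In the remaining classes, Lemma~\ref{L:count}(a) gives $\norm{T_{N,M}}\lesssim A^{1/2}V$, which proves the second claim.
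\end{proof}

The same device controls the maximal function $\mathcal Mf=\sup_T\avg{|f|}_T\one_T$, taken over all tents.

\begin{lemma}\label{L:max}
For $1<r<\infty$ we have $\norm{\mathcal M}_{L^r(w)}\lessapprox[w]_{B_r}^{1/(r-1)}$.
\end{lemma}

\begin{proof}
By (ii) and linearization, it is enough to bound a kernel $k$ as in Lemma~\ref{L:count} with $X_R=Q_R$ and disjoint sets $Y_R$. Let $k_N$ be the part where $N_c\le n_c(x,R)<2N_c$, and put $V=\prod N_c$. Lemma~\ref{L:count}(a) gives $\norm{k_N}\lesssim(AV)^{1/r}$.

Now insert $j$ points as above, with $B=\{1,\dots,d\}$. Each of the $j+1$ kernels has $K\lesssim V$ and $K'=1$, so
\[
\norm{k_N}\lesssim\big(Cj^dt^{-1/r'}\big)^j(AV)^{1/r},\qquad t=V/A^{1/(r-1)}.
\]
Take $j$ to be the integer part of a small multiple of $t^{1/(r'd)}$. Then the classes with $t\ge CL^{r'd}$ contribute $O(1)$. The other classes contribute $\lessapprox(A^{1+1/(r-1)})^{1/r}=A^{1/(r-1)}$.
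\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:berezin}]
By (i) and (iii), for $z\in K_x$ the quantity $|\mathcal Bf(z)|$ is dominated by finitely many sums $\sum_{R:\,x\in Q_R}\frac{m(x)}{m(R)}\avg{|f|}_{Q_R}$. These are geometric series, so $|\mathcal Bf|\lesssim\mathcal Mf$. Apply Lemma~\ref{L:max}.
\end{proof}

The last lemma concerns a single tree. It is a quantitative version of the parallel stopping time argument; compare \cite{LSSU}. Put $\mu^*(z)=\max\{\mu(Q_I)/m(I):z\in Q_I\}$.

\begin{lemma}\label{L:labels}
Let $\mu,\nu\ge0$ be finitely supported on a tree, and let $\ell\ge1$. To each vertex $z$ one can attach sets $\cX(z),\cY(z)$ of $O(\ell^2)$ ancestors of $z$ with two properties. First, if $I\in\cX(x)$ and $z$ lies on the path from $I$ to $x$, then $I\in\cX(z)$. Second, for some $\delta>0$ depending only on \eqref{E:sparse},
\[
\sum_I\ \sum_{\substack{x,y\in Q_I\\ I\notin\cX(x),\ I\notin\cY(y)}}\frac{\mu(x)\nu(y)}{m(I)}\lesssim2^{-\delta\ell}\sum_zm(z)\mu^*(z)\nu^*(z).
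\]
\end{lemma}

\begin{proof}
We may assume $\mu,\nu\ne0$. The function $a(I)=\lfloor\log_2\nu^*(I)\rfloor$ is nondecreasing along descending paths. Call $I$ \emph{$\nu$-fresh} if $|I|<\ell$ or if $a(I)$ exceeds the value of $a$ at the $\ell$-th ancestor of $I$. A path contains at most $\ell$ such vertices for each value of $a$. Let $\cX(x)$ consist of the $\nu$-fresh ancestors $I$ of $x$ with $a(I)\ge a(x)-\ell$. Define $\cY$ in the same way from $\mu$. The cardinality bound and the first property are clear.

The terms in which $I$ is $\nu$-fresh and $I\notin\cX(x)$ contribute $\lesssim\ell2^{-\ell}\sum_x\mu(x)\nu^*(x)$, and $\mu(x)\le m(x)\mu^*(x)$. The terms in which $I$ is $\mu$-fresh are symmetric. If $I$ is fresh for neither measure, it contributes at most $4m(I)\mu^*(z)\nu^*(z)$, where $z$ is its $\ell$-th ancestor. Iterating \eqref{E:sparse} shows that the numbers $m(I)$ belonging to a given $z$ sum to $\lesssim2^{-\delta\ell}m(z)$.
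\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

\subsection{The case $p=2$}
By Lemma~\ref{L:trunc} we may fix one of the $O(L^{2d})$ classes with $V\lessapprox A$. Fix also $\mu,\nu$ with $\norm\mu=\norm\nu'=1$.

Order the coordinates so that the two largest values of $\min\{N_c,M_c\}$ occur at $c=1,2$. Then
\[
V_0:=\prod_{c\ge3}\min\{N_c,M_c\}\le V^{1-2/d}.
\]
It suffices to show that the triples of the class contribute $\lessapprox AV_0^{1/2}$. The problem is symmetric under the exchange of $(x,\mu,\sigma,N)$ with $(y,\nu,w,M)$, and under the exchange of the first two coordinates. So we may assume
\begin{equation}\label{E:wlog}
N_1/M_1\ge\max\{N_2/M_2,\ M_2/N_2\}.
\end{equation}
Put $H=\max\{N_2,M_2\}$ and $B=\{1\}\cup\{c\ge3:N_c\ge M_c\}$. Note that $2\notin B$.

To each triple we assign a \emph{position} $\zeta=(\zeta_2,\dots,\zeta_d)$. For $c\in B$ let $\zeta_c=R_c$. For $c\notin B$ let $\zeta_c$ be the first vertex on the path from $R_c$ to $y_c$ whose generation is divisible by $\lceil M_c/2\rceil$. For $c\notin B$ two facts follow. The path from $\zeta_c$ to $y_c$ has at least $M_c/2$ vertices, and any one of these vertices determines $\zeta_c$ up to five choices.

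For each $\zeta$ define two measures on the first tree,
\[
\nu_\zeta(y_1)=\nu(\{y_1\}\times Q_\zeta),\qquad\mu_\zeta(x_1)=\sum_{S:\ \zeta\in Q_S}\frac{\mu(\{x_1\}\times Q_S)}{m(S)}.
\]
Here $S$ runs over the product of the last $d-1$ trees. Apply Lemma~\ref{L:labels} to this pair with $\ell\simeq L$, obtaining sets $\cX_\zeta$ and $\cY_\zeta$. We split the triples into three groups.

\smallskip
\emph{Triples with $R_1\notin\cX_\zeta(x_1)$ and $R_1\notin\cY_\zeta(y_1)$.}
Write $z=(z_1,\zeta)$ and $T\mu(z)=\sum_xT(x,z)\mu(x)$. Then $\mu_\zeta^*(z_1)\le T\mu(z)$ and $\nu_\zeta^*(z_1)\le m(\zeta)T\nu(z)$. By Lemma~\ref{L:labels} and \eqref{E:weights}, these triples contribute at most a constant times
\[
2^{-\delta\ell}\sum_zm(z)\,T\mu(z)\,T\nu(z)\lesssim2^{-\delta\ell}\norm T^2\lesssim2^{-\delta\ell}A^4.
\]
This is $O(1)$ when $\ell$ is a large multiple of $L$.

\smallskip
\emph{Triples with $R_1\in\cY_\zeta(y_1)$.}
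Use Lemma~\ref{L:count}(b). The point $x$ leaves $\lesssim N_1\prod_{c\ge3}N_c$ choices for $R'$. The point $y$ leaves $\lesssim\prod_{c\ge3}M_c$ choices for $R_3,\dots,R_d$, then $O(1)$ choices for $\zeta$, and then $O(\ell^2)$ choices for $R_1$. The square of the contribution is therefore
\[
\lesssim A\,H\,N_1\,\ell^2\prod_{c\ge3}N_cM_c=\ell^2AVV_0\lessapprox A^2V_0.
\]

\smallskip
\emph{Triples with $R_1\in\cX_\zeta(x_1)$.}
Insert one point $z$. For $c\in B$ choose $z_c$ on the path from $R_c$ to $x_c$. For $c\notin B$ choose $z_c$ on the path from $\zeta_c$ to $y_c$. The number of choices is
\[
\gtrsim W:=N_1M_2\prod_{c\ge3}\max\{N_c,M_c\}.
\]
Put $R^0=(z_B,R_{B^c})$ and $R^1=(R_B,z_{B^c})$. By \eqref{E:telescope} with $j=1$, the kernel of this group is $\lesssim W^{-1}k^0\circ k^1$, where $k^0$ joins $x$ to $z$ through $R^0$ and $k^1$ joins $z$ to $y$ through $R^1$. Lemma~\ref{L:count}(b) gives
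\[
\norm{k^0}^2\lesssim AH\cdot N_1\prod_{c\ge3}N_c\cdot\prod_{c\ge3,\ c\notin B}M_c.
\]

For $k^1$, the first property in Lemma~\ref{L:labels} shows that $R_1\in\cX_\zeta(z_1)$. So $z$ leaves $\lesssim\prod_{c\ge3,\,c\in B}N_c$ choices for $R_{B\setminus\{1\}}$, then $O(1)$ choices for $\zeta$, and then $O(\ell^2)$ choices for $R_1$. The point $y$ leaves $\lesssim\prod_cM_c$ choices for $R^1$. Lemma~\ref{L:count}(a) gives
\[
\norm{k^1}^2\lesssim A\ell^2\prod_{c\ge3,\ c\in B}N_c\cdot M_1M_2\prod_{c\ge3}M_c.
\]
Multiplying, and using \eqref{E:wlog},
\[
W^{-2}\norm{k^0}^2\norm{k^1}^2\lesssim\ell^2A^2V_0\,\frac{HM_1}{N_1M_2}\le\ell^2A^2V_0.
\]
This proves the theorem for $p=2$.

\subsection{The case $p\ne2$}
We extrapolate as in \cite{Duo}. Let $p>2$, $A=[w]_{B_p}$ and $\sigma=w^{-1/(p-1)}$. Let $f\in L^p(w)$ and $g\in L^{p'}(\sigma)$ be nonnegative with norm one. Since $[\sigma]_{B_{p'}}=A^{p'-1}$, Lemma~\ref{L:max} shows that the norm $a$ of $\mathcal M$ on $L^{p'}(\sigma)$ is $\lessapprox A$. The function $G=\sum_{j\ge0}(2a)^{-j}\mathcal M^jg$ satisfies $g\le G$, $\norm G_{L^{p'}(\sigma)}\le2$ and $\mathcal MG\le2aG$.

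Put $u=w^{1/(p-1)}G^{(p-2)/(p-1)}$. H\"older's inequality gives
\[
[u]_{B_2}\le A^{\frac1{p-1}}(2a)^{\frac{p-2}{p-1}}\lessapprox A,\qquad\int f^2u\,dv\lesssim1,\qquad\int g^2u^{-1}\,dv\le\int G^{p'}\sigma\,dv\lesssim1.
\]
The case $p=2$ now yields $\int(P^+f)g\,dv\lessapprox A^{3/2-1/d}$. The case $p<2$ follows by duality, because $P^+$ is symmetric.\qed

\section{Sharp Examples and a Counterexample}\label{S:ex}

\subsection{From trees to the polydisc}
Let $\mathcal S$ be a finite rooted tree in which each vertex has at most seven children. Fix an integer $\Gamma\ge1$ and put $q=100^\Gamma$. For $z\in\mathcal S^d$ put $|z|=\sum_c|z_c|$ and $m(z)=q^{-2|z|}$. Let $x\vee y$ be the coordinatewise last common ancestor. In this section $\sigma>0$ denotes a density on $\mathcal S^d$, and
\[
U\sigma(z)=\sum_{z'\in Q_z}\frac{m(z')}{m(z)}\,\sigma(z'),\qquad[\sigma]=\max_z\,U\sigma(z)\,U(1/\sigma)(z).
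\]

\begin{lemma}\label{L:transfer}
There is a weight $w$ on $\D^d$ with $[w]_{B_2}\lesssim\Gamma^{2d}[\sigma]$, and there are disjoint sets $E_z$ of measure $\simeq m(z)$ on which $w=1/\sigma(z)$. Each $E_z$ contains a polydisc of comparable measure. The Bergman kernel $K$ has the following properties.
\begin{itemize}
\item[(a)] If $x\in Q_z$, then $|K|\gtrsim1/m(z)$ on $E_z\times E_x$.
\item[(b)] Let $d=6$ and let $\Gamma$ be large. If no $x_c$ is an ancestor or a descendant of $y_c$, then $\operatorname{Re}K\gtrsim1/m(x\vee y)$ on $E_y\times E_x$.
\end{itemize}
\end{lemma}

\begin{proof}
Subdivide each edge into $\Gamma$ edges, one coordinate at a time. At the vertex $\tau$ a fraction $\theta$ of the way from $\alpha$ to its child $\alpha'$, put $\sigma(\tau)=\sigma(\alpha)^{1-\theta}\sigma(\alpha')^\theta$, and define $m$ by the same rule. Let $S=m\,U\sigma$ be the mass of a tent before the subdivision. By H\"older's inequality and $S(\alpha')\le S(\alpha)$, the new tent at $\tau$ has mass $\lesssim\Gamma S(\alpha)^{1-\theta}S(\alpha')^\theta$. The same holds for $1/\sigma$. So each coordinate multiplies $[\sigma]$ by $O(\Gamma^2)$.

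To a vertex $\tau$ of generation $k$ in the subdivided tree assign an arc $J_\tau$ of length $\epsilon100^{-k}$, where $\epsilon$ is a small absolute constant. Place the arcs of its children in the middle third of $J_\tau$, at mutual distances at least $|J_\tau|/100$. Let $D_\tau$ be the Carleson box over $J_\tau$, except that $D_\tau=\D$ at the root. Let $E_\tau$ be $D_\tau$ with the boxes of its children removed. Take products, and put $w=1/\sigma(\tau)$ on $E_\tau$.

Given a Carleson tent $T\subset\D$, let $\tau$ be the deepest vertex with $T\subset D_\tau$. Since $T$ is connected, it meets $E_\tau$. Either $|T|\simeq|D_\tau|$, or $T$ is so small that it meets only $E_\tau$ and the sets $E_{\tau'}$ of the children. In both cases $\avg h_T\lesssim\avg h_{D_\tau}$ for every $h\ge0$ that is constant on the sets $E_\tau$. Applying this in each variable bounds $[w]_{B_2}$.

Part (a) holds because both points lie in the same product of boxes. In (b), the arguments of the $c$-th coordinates of the two points differ by some $\phi_c$ with $|\phi_c|\simeq q^{-|x_c\vee y_c|}$ and $|\phi_c|\le\epsilon$. Their distances to the circle are $O(|\phi_c|/q)$. So the $c$-th factor of $K$ is $-\phi_c^{-2}(1+O(\epsilon+1/q))$, and there are six factors.
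\end{proof}

\subsection{Proof of Theorem \ref{T:two}}
The upper bound is Theorem~\ref{T:main}. For the sharpness of the exponent, let $\xi$ be the first complex coordinate of $z_1$ and put $w=|1-\xi|^{\delta-\gamma_1}$. Then $[w]_{B_p}\simeq1/\delta$. The function $\log(1-\xi)$ lies in the Bloch space, so it equals $Pf$ for a bounded $f$ \cite[Chapter 3]{Zhu}. We have $\norm f_{L^p(w)}\lesssim\delta^{-1/p}$ and $\norm{Pf}_{L^p(w)}\simeq\delta^{-1-1/p}$. This settles $p\ge2$, and duality settles $p<2$.

For the logarithm, let $\Gamma=1$ and let $\mathcal S$ be a path of length $\lfloor A/4\rfloor$. Label a point of $\mathcal S^2$ by its distances $(i,j)$ from the deepest point $x$. Define $s=m\sigma$ and $S$ by the recurrence
\[
s=\one_{\{x\}}+S/A,\qquad S(i,j)=\sum_{i'\le i,\ j'\le j}s(i',j').
\]
Then $S(i+1,j)-S(i,j)\le\frac{j+1}AS(i+1,j)$, so $S$ at most doubles in one step. Since $m^2$ changes by the factor $100^4$ in one step, $U(1/\sigma)\lesssim Am/S$. As $U\sigma=S/m$, we get $[\sigma]\lesssim A$.

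If $(i+1)(j+1)\le A/2$, then $S(i,j)\le1+S(i,j)/2$, so $S(i,j)\le2$. Thus $s\le2/A$ at $\gtrsim A\log A$ points. Let $f$ be the indicator of a bidisc in $E_x$ of comparable measure. The mean value property and Lemma~\ref{L:transfer}(a) give
\[
\frac{\norm{Pf}_{L^2(w)}^2}{\norm f_{L^2(w)}^2}\gtrsim s(x)\sum_z\frac1{s(z)}\gtrsim A^2\log A.\qed
\]

\subsection{Proof of Theorem \ref{T:six}}
It suffices to treat $d=6$, since the weight may ignore the other variables. Let $M$ be a large integer. Choose $\Gamma\simeq\log M$ so that $q$ exceeds a large fixed power of $M$. Constants $C$ below do not depend on that power. Put $\beta=6M+2$ and $N=M\beta\simeq M^2$. Let $\mathcal S$ be the tree of words of length at most $N$ over the field $\mathbb F_7$. On $\mathcal S^6$, let $\dist$ be the sum of the six tree distances. The coordinates $c=1,\dots,6$ are also regarded as elements of $\mathbb F_7$, and are split into the \emph{groups} $\{1,2,3\}$ and $\{4,5,6\}$.

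\smallskip
\emph{Step 1: two sets of points.}
Let $x=(x^1,x^2)$ be a pair of polynomials in $\mathbb F_7[X,Y]$, and let $c$ belong to the $i$-th group. The word $x_c$ consists of $M$ blocks of length $\beta$, numbered $j=0,\dots,M-1$. Block $j$ contains, in this order,
\begin{itemize}
\item $4M$ zeros;
\item the coefficients of $(X-c)^j(Y-c)^l$ in $x^i$, for $l=0,\dots,M$;
\item the same coefficients of the other polynomial.
\end{itemize}
Let $F\subset\mathcal S^6$ be the set of points that come from pairs of degree less than $M$ in each variable.

For $t\in\mathbb N_0^6$ with $\sum t_c=M-1$, put $\pi_t=\prod_c(X-c)^{t_c}$. Given $x\in F$ and polynomials $u^1,u^2\in\mathbb F_7[Y]$ of degree exactly $M$, form $y=x+\pi_t\cdot(u^1,u^2)$. Cut the word $y_c$ after $t_c\beta+5M+1$ letters, that is, after the second item of block $t_c$. Let $G$ be the set of points obtained in this way.

A point of $G$ determines $t$ by the lengths of its words. It also determines the pair $y$: the complete blocks give $y$ modulo $\pi_t$, and the last letters give the rest. The last letter of $y_c$ is nonzero, while every word coming from $F$ has a zero in that place. So Lemma~\ref{L:transfer}(b) applies to all $x\in F$ and $y\in G$.

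Put $\Theta=(M-1)\beta+26M$, and let $x\in F$ and $y\in G$ be arbitrary. Suppose first that $y-x=\pi_t\cdot(u^1,u^2)$. Then
\begin{equation}\label{E:prefix}
|x_c\vee y_c|=t_c\beta+4M+s_c,
\end{equation}
where $s_c$ is the order of vanishing of $u^i$ at $c$. The $s_c$ in a group sum to at most $M$, so $|x\vee y|\le\Theta$. Equality holds exactly when each $u^i$ is a constant multiple of $\prod(Y-c)^{s_c}$, the product being over the $i$-th group. In that case we call $(x,y)$ an \emph{edge}.

If $y-x$ is not of this form, then $x_c$ and $y_c$ share $t'_c\le t_c$ complete initial blocks, where $r=\sum(t_c-t'_c)\ge1$. Each missing block costs at least $5M$ letters, so
\[
|x\vee y|\le\Theta+4M-5Mr\le\Theta-Mr.
\]

Both $|x|$ and $|y|$ are constants. Hence $\dist(x,y)\ge D:=|x|+|y|-2\Theta$, with equality exactly for edges. Counting the choices of $t$ and $s$ shows that
\begin{equation}\label{E:degrees}
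\text{each $x$ lies in $\simeq M^9$ edges, and each $y$ lies in $\simeq M^4$ edges.}
\end{equation}
Given $y$, an edge is determined by $s$.

We also need a bound for pairs that are nearly edges. Suppose $|x\vee y|\ge\Theta-j$. In the first case above, $u^i$ is $\prod(Y-c)^{s_c}$ times a polynomial of degree at most $j$. In the second case, $y-x$ is $\pi_{t'}$ times a pair with $2(r+1)(M+1)\le8j$ coefficients. So, given either one of $x$ and $y$,
\begin{equation}\label{E:near}
\text{the other has at most $M^C7^{Cj}$ possible values with $\dist(x,y)\le D+j$.}
\end{equation}

\smallskip
\emph{Step 2: a preliminary weight.}
In the spirit of the Jones factorization \cite{Jon}, put
\[
\Phi(z)=\sum_{x\in F}q^{-\dist(z,x)},\qquad\Psi(z)=\sum_{y\in G}q^{-\dist(z,y)}N^{\#\{c:\,y_c\notin Q_{z_c}\}},\qquad\sigma_0=\Phi/\Psi.
\]
We claim that $[\sigma_0]\lesssim N^6$.

Fix $z$. For $z'\in Q_z$ write $k=|z'|-|z|$ and $k_c=|z'_c|-|z_c|$. We say that coordinate $c$ \emph{moves} if $k_c>0$. For a word $a$, consider the terms
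\begin{equation}\label{E:oneco}
q^{-k_c-\dist(z'_c,a)+\dist(z_c,a)},\qquad z'_c\in Q_{z_c}.
\end{equation}
Such a term equals $1$ if $z'_c$ is on the path from $z_c$ to $a$. There are at most $N+1$ of these, and only one if $a\notin Q_{z_c}$. The other terms sum to $O(Nq^{-2})$.

For $S\subset\{1,\dots,6\}$, let $\Psi_S$ be the part of $\Psi(z)$ coming from those $y$ with $\{c:y_c\in Q_{z_c}\}=S$. Choose $S$ to maximize $N^{|S|}\Psi_S$. By \eqref{E:oneco}, $\sum_{z'}q^{-k}\Psi(z')\lesssim N^{|S|}\Psi_S$. Also $\Phi(z')\ge q^{-k}\Phi(z)$. Therefore
\[
U(1/\sigma_0)(z)\lesssim N^{|S|}\Psi_S/\Phi(z).
\]

Next, $\Psi(z')\ge q^{-k}\Psi_SN^{\#\{c\in S:\,k_c>0\}}$. Indeed, when a coordinate $c\in S$ moves, either it moves toward $y_c$ and gains $q^{2k_c}\ge N$, or a new factor $N$ appears in $\Psi$. Using \eqref{E:oneco} again,
\[
U\sigma_0(z)\lesssim N^{6-|S|}\Phi(z)/\Psi_S.
\]
The claim follows.

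\smallskip
\emph{Step 3: the weight.}
Let $Z=\{z:\dist(z,F)+\dist(z,G)=D\}$, and put $\varphi(z)=\dist(z,G)-\dist(z,F)$. For $z\in Z$, let $F(z)$ and $G(z)$ be the sets of nearest points in $F$ and $G$. Every pair $(x,y)\in F(z)\times G(z)$ is an edge, and each $z_c$ lies on the path from $x_c$ to $y_c$. Put
\[
I(z)=\{c:x_c\notin Q_{z_c}\text{ for some }x\in F(z)\}.
\]
For a set $I$ of coordinates, let $h(I)$ be the number of groups that it meets. Define $\sigma=\sigma_0$ off $Z$. On $Z$ define $\sigma=q^\varphi\lambda$, where
\[
\lambda=M^{12}\ \text{ on }F,\qquad\lambda=1\ \text{ on }G,\qquad\lambda(z)=M^{|I(z)|+h(I(z))}\ \text{ elsewhere}.
\]
We will show that $[\sigma]\lesssim M^{12}$.

Let $z\in Z$. By \eqref{E:near}, $F(z)$ has at most $M^C$ elements, and the points outside $F(z)$ carry a fraction $O(M^C/q)$ of $\Phi(z)$. The same is true for $G(z)$ and $\Psi_0(z)=\sum_yq^{-\dist(z,y)}$. In particular, $M^{-C}\le\sigma/\sigma_0\le M^C$ everywhere.

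Say that $z'\in Q_z$ \emph{approaches} a point if its distance to that point is smaller by $k$ than that of $z$. Say that $z'$ \emph{leaves} the point if the distance is larger by $k$. Call $z'$ \emph{$F$-tight} if $z\in Z$ and $z'$ approaches a point of $F(z)$ and leaves a point of $G(z)$. In that case:
\begin{itemize}
\item $z'\in Z$ and $\varphi(z')=\varphi(z)+2k$;
\item $F(z')\subset F(z)$, and $z'$ approaches every point of $F(z')$;
\item $G(z)\subset G(z')$, and $z'$ leaves every point of $G(z)$.
\end{itemize}
Define \emph{$G$-tight} by interchanging $F$ and $G$. Then $\varphi(z')=\varphi(z)-2k$.

\smallskip
\emph{Step 4: descendants that are not tight.}
Let $\sum'$ run over those $z'\in Q_z$ that are not $F$-tight and for which $z\in Z$ or $z'\in Z$. We claim that
\begin{equation}\label{E:loose}
{\sum}'q^{-2k}\sigma_0(z')\lesssim M^Cq^{-1}\sigma_0(z).
\end{equation}
At the cost of a factor $N^6$ we may replace $\Psi$ by $\Psi_0$. The summand divided by $\sigma_0(z)$ is then $a(z')b(z')$, where
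\[
a(z')=q^{-k}\Phi(z')/\Phi(z),\qquad b(z')=q^{-k}\Psi_0(z)/\Psi_0(z').
\]
Here $b\le1$, and $\sum a\lesssim N^6$ by \eqref{E:oneco}. Let $z^\circ=z$ if $z\in Z$, and let $z^\circ=z'$ otherwise. Since $z'$ is not $F$-tight, either it leaves no point of $G(z^\circ)$ or it approaches no point of $F(z^\circ)$.

In the first case, the points of $G(z^\circ)$ contribute at most $1/q$ to $b(z')$. The other points contribute $O(M^C/q)$, by Step 3. So these $z'$ are acceptable.

In the second case, expand $a(z')$ as a sum over $x$. By \eqref{E:oneco}, the pairs $(z',x)$ in which $x$ is not approached contribute $O(N^6q^{-2})$ in total. An approached $x$ lies outside $F(z^\circ)$. By Step 3 and \eqref{E:oneco}, these pairs contribute $O(N^6M^C/q)$. This proves \eqref{E:loose}.

The same proof applies to $1/\sigma_0$, with ``$G$-tight'' in place of ``$F$-tight''. If $z\notin Z$, it follows that $U\sigma(z)\lesssim U\sigma_0(z)$ and $U(1/\sigma)(z)\lesssim U(1/\sigma_0)(z)$, so Step 2 applies. If $z\in Z$, it remains to prove that
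\begin{equation}\label{E:tight}
\sum_{z'\ F\text{-tight}}\lambda(z')\lesssim M^{12},\qquad\sum_{z'\ G\text{-tight}}\frac1{\lambda(z')}\lesssim1.
\end{equation}

\smallskip
\emph{Step 5: tight descendants.}
For the first sum, fix $y\in G(z)$ and a set $I$. Consider the $F$-tight $z'$ with $I(z')=I$, and pick $x\in F(z')$. No coordinate in $I$ moves. For $c\notin I$, the vertex $z'_c$ lies on the path from $z_c$ down to $x_c$. Hence $x_c\vee y_c=z_c\vee y_c$, and $s_c$ is known by \eqref{E:prefix}.

The numbers $s_c$ in each group sum to $M$, so there are $\lesssim M^{|I|-h(I)}$ choices for $x$. For each $x$ there are $\lesssim N^{6-|I|}$ choices for $z'$. The total is
\[
\lesssim M^{|I|-h(I)}\,M^{12-2|I|}\,M^{|I|+h(I)}=M^{12}.
\]
If $z'\in F$, then $I=\emptyset$, so there is at most one such $z'$, and it adds $M^{12}$. On $G$ the value of $\lambda$ is smaller than the one used in this count.

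For the second sum, fix $x\in F(z)$. Consider the $G$-tight $z'$ whose set of moving coordinates is $S$, and pick $y\in G(z')$. Since $z'$ leaves $x$, we have $S\subset I(z')$. So $1/\lambda(z')\le M^{-|S|-h(S)}$ unless $z'\in G$.

For $c\in S$, the vertex $z'_c$ lies on the path from $z_c$ down to $y_c$. Hence $x_c\vee y_c=x_c\vee z_c$, and both $t_c$ and $s_c$ are known. Now comes the point of the construction. The word $y_c$ depends on the other entries of $t$ only through the nonzero scalar $\prod_{e\ne c}(c-e)^{t_e}\in\mathbb F_7$. So, up to $O(1)$ choices, $y_c$ is determined by the three numbers $s_e$ of its group. One of these is known and their sum is $M$. There are thus $\lesssim M^{h(S)}$ choices for $y_S$, and then $\lesssim M^{|S|}$ choices for $z'$. The total is $O(1)$.

Finally, if $z'\in G$, then $z'$ lies below $z$ in every coordinate. All of $t$ and $s$ are known, so there are $O(1)$ such points. This proves \eqref{E:tight}, and hence $[\sigma]\lesssim M^{12}$.

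\smallskip
\emph{Step 6: the norm.}
Let $w$ be given by Lemma~\ref{L:transfer}, so that $[w]_{B_2}\lesssim M^{12}\log^{12}M$. Put
\[
f=w^{-1}\sum_{x\in F}\one_{E_x},\qquad g=w\sum_{y\in G}\one_{E_y}.
\]
The masses $a=m(x)\sigma(x)$ and $b=m(y)/\sigma(y)$ are constant on $F$ and on $G$, respectively. They satisfy $ab=M^{12}q^{-4\Theta}$. Let $e$ be the number of edges. By Lemma~\ref{L:transfer}(b), every pair $(x,y)$ contributes positively to $\operatorname{Re}\langle Pf,g\rangle$. Keeping only the edges and using \eqref{E:degrees},
\[
\norm P_{L^2(w)}\gtrsim\frac{e\,ab\,q^{2\Theta}}{(a\,\#F)^{1/2}(b\,\#G)^{1/2}}
=M^6\Big(\frac e{\#F}\cdot\frac e{\#G}\Big)^{1/2}\simeq M^{25/2}.
\]
Letting $M\to\infty$ completes the proof.\qed

\section{Proof of Theorem \ref{T:szego}}\label{S:szego}

In this section $A=[w]_{A_2}$, $L=\log(eA)$, $\sigma=1/w$ and $u_R=\avg\sigma_R$. The operator $\mathcal M$ is now the dyadic strong maximal function.

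For \eqref{E:bessel} it suffices to consider real $f$ and finitely many rectangles inside one top rectangle, which we rescale to $[0,1)^d$. Replace $f$ and $\sigma$ by their averages over the cubes of a fine generation. This leaves the left side unchanged, and it increases neither $\int f^2/\sigma$ nor the dyadic characteristic. We thus work in a finite grid, and we identify a point with the smallest cube containing it. Every slice of $w$ has characteristic at most $A$.

\subsection{Carleson families}
A family of numbers $\lambda_R\ge0$ is \emph{$\kappa$-Carleson} if
\[
\sum_R\lambda_Ra_R|R|\le\kappa\int\sup_Ra_R\one_R\qquad\text{whenever }a_R\ge0.
\]
Applying the definition in each set of variables shows that these constants multiply under tensor products. We write $\lambda[Q]=\sum_{R\supset Q}\lambda_R$, which increases as $Q$ shrinks.

\begin{lemma}\label{L:local}
Let each point $y$ be assigned a dyadic rectangle $R(y)\ni y$. There are $C_d$-Carleson families $\lambda^y$, supported on the subrectangles of $R(y)$ and with $\lambda^y_{R(y)}\ge1$, such that for all $Q$ and all $t\ge1$,
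\[
\int_{\{y:\ R(y)\supset Q,\ \lambda^y[Q]\le t\}}\frac{dy}{|R(y)|}\le C_d\,t\log^{C_d}(et).
\]
\end{lemma}

\begin{proof}
We use induction on $d$. Below, $B$ runs over the nonempty proper subsets of $\{1,\dots,d\}$; for $d=1$ there are none. Freeze $y_{B^c}$ and apply the inductive hypothesis to the map $y_B\mapsto R_B(y)$. This gives families $\lambda^{y,B}$ in the variables $B$. Let $C'$ be the largest constant for fewer than $d$ variables, and put $\Lambda(q)=q\log^{C'+2}(eq)$.

For $q=1,2,4,\dots$ and $I\subset R_B(y)$, define
\[
\eta^{y,B,q}_I=\frac1{\Lambda(q)}\int\one\big\{R_B(z)=I,\ R_{B^c}(z)\supset R_{B^c}(y),\ \lambda^{z,B^c}[R_{B^c}(y)]\le q\big\}\frac{dz}{|R(z)|}.
\]
In the sum $\sum_I\eta^{y,B,q}_Ia_I|I|$, bound $a_{R_B(z)}$ by $\sup_Ia_I\one_I(z_B)$ and integrate first in $z_{B^c}$. The inductive hypothesis shows that $\eta^{y,B,q}$ is Carleson with constant $O(\log^{-2}(eq))$.

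The family $\xi_R=|\{z:R(z)=R\}|/|R|$ is $1$-Carleson. Let $\xi^y$ be its restriction to $R\subset R(y)$, and let $\delta_R$ be the unit mass at $R$. Put
\[
\lambda^y=\delta_{R(y)}+\xi^y+\sum_B\Big(\delta_{R_B(y)}+\sum_q\eta^{y,B,q}\Big)\otimes\lambda^{y,B^c}.
\]
This family is Carleson with a constant depending only on $d$.

Fix $Q$ and $t$, and let $d\omega=dy/|R(y)|$. On the set in the statement, $1\le\lambda^{y,B}[Q_B]\le t$ for every $B$. Split this set into $O(\log^{2^d}(et))$ pieces $Z$, on each of which $q_B/2<\lambda^{y,B}[Q_B]\le q_B$ for fixed powers of two $q_B$. If $y,z\in Z$, the sides of $R(y)$ and $R(z)$ are nested in each coordinate. So either one rectangle contains the other, or for some $B$,
\begin{equation}\label{E:cross}
R_B(z)\subset R_B(y),\qquad R_{B^c}(z)\supset R_{B^c}(y).
\end{equation}

Since $\xi^y[Q]\le t$, the nested pairs have $\omega\times\omega$ measure at most $2t\,\omega(Z)$. Now fix $y$ and $B$, and put $q=q_{B^c}$. A point $z\in Z$ satisfying \eqref{E:cross} has $\lambda^{z,B^c}[R_{B^c}(y)]\le\lambda^{z,B^c}[Q_{B^c}]\le q$. So the $\omega$ measure of these points is at most
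\[
\Lambda(q)\,\eta^{y,B,q}[Q_B]\le\frac{2\Lambda(q)}q\,\eta^{y,B,q}[Q_B]\,\lambda^{y,B^c}[Q_{B^c}]\le\frac{2\Lambda(q)}q\,t\lesssim\Lambda(t).
\]
Hence $\omega(Z)^2\lesssim\Lambda(t)\,\omega(Z)$. Summing over the pieces completes the induction.
\end{proof}

\begin{lemma}\label{L:embed}
We have $\displaystyle\int\sup_R\frac{\avg f_R^2}{u_R}\one_R\lessapprox A\int f^2w$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a $C_d$-Carleson family supported in $R_0$, and put $b(x)=\lambda[x]$. Jensen's inequality gives $u_R\le A\avg{\sigma^{1/2}}_R^2$. Therefore
\[
\int b\,\sigma=\sum_R\lambda_Ru_R|R|\lesssim A\int\mathcal M(\sigma^{1/2}\one_{R_0})^2\lesssim A\,\sigma(R_0).
\]
Buckley's theorem \cite{Buc}, used in each variable, bounds $\mathcal M$ on $L^2(w)$ by $O(A^d)$. So for $g\ge0$,
\[
\int bg\,\sigma\lesssim\int_{R_0}\mathcal M(g\sigma)\lesssim A^d\norm g_{L^2(\sigma)}\,\sigma(R_0)^{1/2}.
\]
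By duality, $\int b^2\sigma\lesssim A^{2d}\sigma(R_0)$.

Let $R(y)$ attain the supremum at $y$, and take $\lambda^y$ from Lemma~\ref{L:local}. Put $W_y=A+b_y+A^{-2d}b_y^2$, where $b_y(x)=\lambda^y[x]$. The two bounds above give $\avg{W_y\sigma}_{R(y)}\lesssim Au_{R(y)}$. By Cauchy--Schwarz,
\[
\avg f_{R(y)}^2/u_{R(y)}\lesssim A\,\avg{f^2w/W_y}_{R(y)}.
\]
Integrate in $y$ and use Fubini's theorem. For each $x$, Lemma~\ref{L:local} gives
\[
\int_{\{y:\ x\in R(y)\}}\frac{dy}{W_y(x)|R(y)|}\lesssim\sum_{t=1,2,4,\dots}\frac{t\log^{C_d}(et)}{A+t+A^{-2d}t^2}\lessapprox1.\qedhere
\]
\end{proof}

\subsection{A Caccioppoli inequality}
In one variable, write $F_I$ for the average of $F$ on $I$. Write $\Delta_IF$ for half the difference of its averages on the two children, and $\hat I$ for the parent of $I$. Inequalities with a cutoff function, such as the next one, play a similar role in product Hardy space theory; compare \cite{Mer}.

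\begin{lemma}\label{L:cacc}
Let $0<\epsilon\le\frac12$ and $\theta=1-\epsilon$. For real functions $F,\psi$ and $u>0$ on a finite dyadic grid,
\[
\sum_I|\Delta_IF|^2u_I^{-\theta}\psi_I^2|I|\lesssim\epsilon^{-2}\Big(\int F^2u^{-\theta}\psi^2+\sum_IF_I^2u_I^{-\theta}|\Delta_{\hat I}\psi|^2|I|\Big).
\]
\end{lemma}

\begin{proof}
Fix $I$ and drop it from the notation. Normalize $u=1$, and label the children so that $u_\pm=1\pm s$ with $s\ge0$. Put $U_\pm=u_\pm^\theta$, $\beta_\pm=F_\pm^2/U_\pm$ and $\beta=F^2$. Let $\bar U$ and $\bar\beta$ be the means over the two children, and let $D=\bar\beta-\beta$. Then
\[
\bar\beta=\frac{F^2}{\bar U}+\frac12\sum_\pm\frac{(F_\pm-FU_\pm/\bar U)^2}{U_\pm}.
\]
Concavity gives $1-\bar U\gtrsim\epsilon s^2$. Also $U_\pm\le2$ and $0\le U_+/\bar U-1\le s$. Hence
\begin{equation}\label{E:convex}
D\gtrsim\epsilon\,(s^2F^2+|\Delta F|^2).
\end{equation}

Next, $|\beta_+-\beta|\lesssim(|\Delta F|+s|F|)(|F|+|\Delta F|)$. We also have $F^2+|\Delta F|^2\le2\bar\beta$ and $D\le\bar\beta$. So $\Delta\beta:=\beta_+-\bar\beta$ satisfies $|\Delta\beta|^2\lesssim D\bar\beta/\epsilon$. It follows that
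\[
\frac12\sum_\pm\beta_\pm\psi_\pm^2-\beta\psi^2=D\psi^2+2\psi\,\Delta\psi\,\Delta\beta+\bar\beta|\Delta\psi|^2\ge\frac12D\psi^2-\frac C\epsilon\,\bar\beta|\Delta\psi|^2.
\]
Undo the normalization, multiply by $|I|$ and sum. The left side telescopes to at most $\int F^2u^{-\theta}\psi^2$. Now use \eqref{E:convex}.
\end{proof}

\subsection{Proof of \eqref{E:bessel}}
Take $\epsilon=1/(2L)$ and $\psi=w^{\epsilon/2}$. By Jensen's inequality,
\[
u_R^\epsilon\avg\psi_R^2\simeq1,\qquad u_R^\epsilon\simeq\avg{\sigma^\epsilon}_R,\qquad[\sigma^\epsilon]_{A_2}\lesssim1.
\]
Let $\Delta_R$ be the product of the one-variable differences. The left side of \eqref{E:bessel} is then comparable to $\sum_R|\Delta_Rf|^2u_R^{-\theta}\avg\psi_R^2|R|$.

Apply Lemma~\ref{L:cacc} in each variable in turn. This is legitimate because averages and differences in the other variables commute with averaging in the current one. We obtain the bound
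\[
CL^{2d}\sum_{T\subset\{1,\dots,d\}}\int\sum_{R}\frac{\avg f_R^2}{u_R}\,u_R^\epsilon|\Delta_{\hat R}\psi|^2\,|R|\,dx_{T^c}.
\]
Here $R$ runs over rectangles in the variables $T$, all functions are restricted to the slice $x_{T^c}$, and $\hat R$ is the product of the parents of the sides of $R$.

On each slice, $\lambda_R=u_R^\epsilon|\Delta_{\hat R}\psi|^2$ is $O(1)$-Carleson. To see this, let $E$ be a union of rectangles and put $\tilde E=\{\mathcal M\one_E\ge2^{-d}\}$. If $R\subset E$, then $\hat R\subset\tilde E$ and $u_R\le2^du_{\hat R}$. Apply the one-parameter weighted square function estimate \cite{Buc,HTV} in each variable, with the weight $\sigma^\epsilon$ of bounded characteristic. This gives
\[
\sum_{R\subset E}\lambda_R|R|\lesssim\sum_S|\Delta_S(\psi\one_{\tilde E})|^2\avg{\sigma^\epsilon}_S|S|\lesssim\int_{\tilde E}\psi^2\sigma^\epsilon=|\tilde E|\lesssim|E|.
\]
Integrating over the level sets of $\sup_Ra_R\one_R$ gives the Carleson property. Lemma~\ref{L:embed}, applied on each slice, now proves \eqref{E:bessel}. The square function bound follows because $\avg w_R\le A/u_R$.

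\subsection{Singular integrals}
A cancellative Haar shift has the bilinear form
\[
\sum_K\sum_{R,R'}a_{K,R,R'}\langle f,h_R\rangle\langle g,h_{R'}\rangle,\qquad|a_{K,R,R'}|\le\frac{|R|^{1/2}|R'|^{1/2}}{|K|},
\]
where $R$ and $R'$ each run over the subrectangles of $K$ of a fixed relative shape. By Cauchy--Schwarz, the term belonging to $K$ is at most
\[
\frac{\sigma(K)^{1/2}w(K)^{1/2}}{|K|}\Big(\sum_R\frac{|\langle f,h_R\rangle|^2}{\avg\sigma_R}\Big)^{1/2}\Big(\sum_{R'}\frac{|\langle g,h_{R'}\rangle|^2}{\avg w_{R'}}\Big)^{1/2}.
\]
The first factor is at most $A^{1/2}$. Sum in $K$ and apply \eqref{E:bessel} to $w$ and to $\sigma$. The shift has norm $\lessapprox A^{3/2}$ on $L^2(w)$, whatever the two shapes are.

By Petermichl's theorem \cite{Pet1}, the Hilbert transform is a constant multiple of an average of such shifts over translated and dilated dyadic grids. Taking tensor products proves the bound for the $d$-fold Hilbert transform. Working on slices, we get the same bound for the product of the Hilbert transforms in any subset of the variables. Hence it also holds for the Fourier multiplier $\one_{(-1/2,\infty)^d}$, which is a modulated linear combination of these products.

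Finally, extend a weight on $\mathbb T^d=\R^d/2\pi\mathbb Z^d$ periodically. This changes its characteristic by a bounded factor. Let $f$ be a trigonometric polynomial, and let $\eta\neq0$ be a Schwartz function whose Fourier transform has compact support. For small $\delta$, the multiplier sends $f(x)\eta(\delta x)$ to $Sf(x)\eta(\delta x)$, where $S$ is the Szeg\H{o} projection. Multiply the squared norm inequality by $\delta^d$ and let $\delta\to0$. This gives the bound for $S$.\qed

\section{Conclusion}\label{S:concl}

Let $\kappa_d$ be the infimum of the admissible $B_2$ exponents for the Bergman projection on $\D^d$. We have shown that $\kappa_2=1$, that $\kappa_d\le\frac32-\frac1d$ for $d\ge2$, and that $\kappa_d\ge\frac{25}{24}$ for $d\ge6$. We have not determined $\kappa_d$ for any $d\ge3$. In particular, we do not know whether it equals $1$ for $d=3,4,5$. The exponent $1$ for the square function is optimal already in one variable \cite{HTV}. We make no claim that the exponent $\frac32$ in Theorem~\ref{T:szego} is optimal for a fixed $d$, and we have not tried to optimize any power of the logarithm.

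\end{document}
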